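\documentclass[12pt,oneside]{article}

\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[3]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{rems}{Remark}

\DeclareMathOperator{\Trace}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hall}{Hall}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NZ}{\mathbb{N}_0}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ipd}[2]{\langle{#1},{#2}\rangle}
\newcommand{\jb}[1]{\langle{#1}\rangle}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\tn}[1]{|\!|\!|{#1}|\!|\!|}

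\title{Localisation and Delocalisation for the Landau Hamiltonian with
  a Random Perturbation of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study $H_B+V$, where $H_B$ is the two-dimensional Landau Hamiltonian
and $V$ is a bounded random potential of Anderson type. No relation is
assumed between the size of $V$ and the field $B$, so the spectrum may
be a half-line. We show that all sufficiently high energies are
dynamically localised, with quantised Hall conductance, apart from
windows of width $O(n^{-1/4}\ln^{1/2}(n))$ about the Landau levels.
Each such window contains a delocalised energy, near which the $q$-th
moment of position is at least $T^{q/2-1-o(1)}$ along a sequence of
times $T$. Hence there are infinitely many mobility edges for every
non-zero field and every strength of disorder.
\end{abstract}

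\section{Introduction}

The Landau Hamiltonian with field strength $B>0$ is the self-adjoint
operator on $L^2(\R^2)$ given by
\[
H_B\,=\,\Pi_1^2+\Pi_2^2,\qquad
\Pi_1=-i\partial_1,\quad \Pi_2=-i\partial_2-Bx_1.
\]
Its spectrum consists of the Landau levels $\lambda_n=B(2n+1)$,
$n\in\NZ$, each of infinite multiplicity. We write $P_n$ for the
corresponding projections.

\medskip

Our aim is to determine whether the quantum Hall effect, and the
delocalised states which accompany it, survive disorder that is much
stronger than the field. We consider $H=H_B+V$ where
\begin{equation}
\label{defV:eq}
V\,=\,W+\sum_{j\in\Z^2}\omega_ju_j,\qquad u_j(x)=u(x-j),
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(a)] The $\omega_j$ are independent, identically distributed,
bounded real random variables, with mean zero and a bounded density.
\item[(b)] The function $u\ge0$ is bounded, measurable and compactly
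supported, and $\sum_ju_j$ is bounded below by a positive constant.
\item[(c)] The background $W=\sum_{g\in2\pi\Z^2}W_ge^{ig\cdot x}$ is
real, with $W_0=0$ and $\sum_g\abs g^2\abs{W_g}<\infty$.
\end{itemize}
None of these involves a smallness condition.

\begin{rems}
The condition $W_0=0$ only fixes the origin of energy. Couplings with
non-zero mean can be absorbed into $W$ if, for instance, $u$ is $C^4$ or
is the indicator function of a unit square. In the latter case, with
$W=0$ and $\omega_0$ uniform on $[-m_0,m_0]$ for some $m_0\ge B$, the
almost sure spectrum is $[B-m_0,\infty)$ and has no gaps at all.
\end{rems}

Let $\chi_x$ be the indicator function of the unit square centred at
$x\in\Z^2$. Following \cite{GKS1}, we measure transport near the support
of a real function $\varphi\in C_0^\infty(\R)$ by the moments
\[
\M_q(\varphi,T)\,=\,\frac1T\int_0^T
\E\,\norm{\jb x^{q/2}e^{-itH}\varphi(H)\chi_0}_2^2\,dt,
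\]
where $\norm\cdot_2$ is the Hilbert--Schmidt norm. Let
$F_E=1_{(-\infty,E)}(H)$ be the Fermi projection and let $Z$ be
multiplication by $(x_1\pm ix_2)/\abs x$. If $[F_E,Z]$ is almost surely
in the third Schatten class then
\begin{equation}
\label{defHall:eq}
\Hall(E)\,=\,\Trace\,(F_E-ZF_EZ^*)^3
\end{equation}
is an integer, and is almost surely constant. This is the Hall
conductance in units of $e^2/h$; see \cite{ASS,BES}. It is shown there
that all Landau levels contribute the same unit amount, and we choose
the sign in $Z$ so that $P_0+\dots+P_n$ gives $n+1$.

\begin{thm}
\label{main:thm}
Let $B>0$ and suppose $V$ satisfies (a), (b) and (c). There are
constants $C_0$ and $n_0$ such that, with
\[
\delta_n\,=\,C_0\,n^{-1/4}\ln^{1/2}(n)
\quad\text{and}\quad
J_n\,=\,(\lambda_n+\delta_n,\,\lambda_{n+1}-\delta_{n+1}),
\]
the following hold for all $n\ge n_0$.
\begin{itemize}
\item[(i)] $\sup_{T\ge1}\M_q(\varphi,T)<\infty$ for all $q\ge0$ and
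$\varphi\in C_0^\infty(J_n)$. Almost surely, the spectrum of $H$ in
$J_n$ is pure point.
\item[(ii)] $\Hall(E)$ is defined and equal to $n+1$ for every
$E\in J_n$.
\item[(iii)] There is an energy $E_n$ with
$\abs{E_n-\lambda_n}\le\delta_n$ such that
\[
\limsup_{T\to\infty}\frac{\ln\M_q(\varphi,T)}{\ln T}\;\ge\;\frac q2-1
\]
for all $q>2$ and all $\varphi$ equal to $1$ near $E_n$.
\end{itemize}
\end{thm}

By (i) and (iii), each window $[\lambda_n-\delta_n,\lambda_n+\delta_n]$
with $n$ large contains a boundary point of the region of dynamical
localisation, that is, a mobility edge.

Localisation away from the Landau levels was proved for strong fields or
weak disorder in \cite{CH2,W,GK2}. The closest earlier work on
delocalisation is due to Germinet, Klein and Schenker. In \cite{GKS1}
they obtained a delocalised energy in each Landau band, assuming that
the potential is too small to close the gaps between the bands. In
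\cite{GKS2} they treated unbounded couplings, for which the gaps are
closed, but still at weak disorder. We are not aware of an earlier proof
of delocalisation, or of a non-zero Hall plateau, for arbitrary field
and disorder.

The conclusion has long been expected on physical grounds. Khmelnitskii
\cite{K} and Laughlin \cite{L} argued that extended states move up in
energy, rather than vanish, as the disorder increases, and $n^{-1/4}$ is
the predicted width of a high Landau level \cite{RS}. Lattice models
behave differently, since they are completely localised at large
disorder \cite{AM}.

\begin{rems}
The transport bound in \cite{GKS1} is $T^{q/4-6}$, valid for all large
$T$. Our exponent is larger, but is obtained only along a sequence of
times. We make no claim about the first $n_0$ levels, the uniqueness of
$E_n$, or the spectral type inside the windows.
\end{rems}

Our starting point is an idea of Elton \cite{E}. For the harmonic
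oscillator with a quasi-periodic perturbation of any size, he showed
that the matrix elements between levels near the $n$-th are
$O(n^{-1/4})$. The perturbation therefore becomes small at high energy
once it is placed between two resolvents. This cannot hold for
\eqref{defV:eq} on the whole plane, because $V$ may be nearly a non-zero
constant on very large regions. In Section \ref{mat:sec} we show that it
does hold, with high probability, on regions whose size is a power of
$n$. Section \ref{res:sec} passes from these regions to the plane, and
Section \ref{fermi:sec} relates transport to the Hall conductance. The
theorem is assembled in Section \ref{pf:sec}, where (iii) is deduced
from the jump in the Hall conductance, as in \cite{BES,GKS1}.

\begin{notation}
The letters $C$ and $c$ denote positive constants which may depend on
$B$, $W$, $u$ and the law of $\omega_0$. Further dependence is indicated
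in brackets, as in $C(n)$. We fix $m_0$ with $\abs{\omega_j}\le m_0$,
and write $\jb x=(1+\abs x^2)^{1/2}$. The operator norm is $\norm\cdot$
and the Schatten norms are $\norm\cdot_p$.

For $s\in[0,1]$ and $\Lambda\subset\Z^2$ we set
\[
H_s^\Lambda\,=\,H_B+sW+s\sum_{j\in\Lambda}\omega_ju_j,
\qquad H_s=H_s^{\Z^2}.
\]
All these operators act on $L^2(\R^2)$; no boundary conditions are used.
For a random operator $A$ and $r\ge0$ let
\[
\tn A_r^2\,=\,\sum_{x\in\Z^2}\jb x^{2r}\,\E\,\norm{\chi_xA\chi_0}_2^2.
\]
We call $A$ covariant if shifting $\omega$ conjugates $A$ by the
corresponding magnetic translation. Functions of $H_s$ are covariant.
For such $A$ the quantity $\E\norm{\chi_xA\chi_y}_2^2$ depends only on
$x-y$, and so $\tn{A^*}_r=\tn A_r$.
\end{notation}

\section{Estimates between Landau Levels}
\label{mat:sec}

In this section $n$ is large and $E$ is a real number with
$\delta:=\abs{E-\lambda_n}\in(0,B]$. Set $S=\abs{H_B-E}^{-1/2}$. Then
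\begin{equation}
\label{harm:eq}
\norm S^2=\delta^{-1}
\quad\text{and}\quad
\sum_{k\le2n}\abs{\lambda_k-E}^{-1}\,\le\,\delta^{-1}+C\ln(n).
\end{equation}
We also record a consequence of the diamagnetic inequality,
\begin{equation}
\label{dia:eq}
\norm{\chi_x(H_B+1)^{-1}\chi_y}_2\,\le\,Ce^{-c\abs{x-y}}.
\end{equation}

Let $D_y=-i\,d/dy$ and let $\phi_k$, $k\in\NZ$, be the normalised
eigenfunctions of $D_y^2+B^2y^2$ on $L^2(\R)$. For $a\in\R^2$ put
$U_a=e^{i(a_1y+a_2D_y)}$ and $\abs a_B=(a_1^2/B+Ba_2^2)^{1/2}$. The
following is Lemma 2.6 of \cite{E}.

\begin{lem}
\label{Elton:lem}
Suppose $a\ne0$, $l\ge2$, $0\le l-k\le\frac12\abs a_B(k+l+1)^{1/2}$ and
$\abs a_B\le(k+l+1)^{1/6}$. Then
\[
\abs{\ipd{U_a\phi_k}{\phi_l}}\,\le\,
\bigl(4\abs a_B^{-1/2}+\tfrac12\abs a_B^2\bigr)(k+l+1)^{-1/4}.
\]
\end{lem}

This deals with the periodic part of $V$. The splitting of indices in
the next proof is the one used in Section 3 of \cite{E}.

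\begin{lem}
\label{per:lem}
We have $\norm{SWS}\le Cn^{-1/4}(\delta^{-1}+\ln(n))$.
\end{lem}

\begin{proof}
The operators $y=-\Pi_2/B$ and $D_y=\Pi_1$ form a canonical pair with
$H_B=D_y^2+B^2y^2$. Both commute with $x_1-y$ and $x_2-D_y/B$. Hence
there is a factorisation $L^2(\R^2)\cong L^2(\R)\otimes L^2(\R)$ in
which $H_B$ acts on the first factor and $e^{ig\cdot x}$ is the tensor
product of $U_a$, $a=(g_1,g_2/B)$, with a unitary operator. Thus
\[
\norm{P_le^{ig\cdot x}P_k}\,=\,\abs{\ipd{U_a\phi_k}{\phi_l}},
\qquad\abs a_B=B^{-1/2}\abs g.
\]
Let $I=\{k:\abs{k-n}\le\kappa n^{1/2}\}$ with
$\kappa=\pi B^{-1/2}/2$. Take $k,l\in I$ and
$g\in2\pi\Z^2\setminus\{0\}$. Since $k+l+1\ge n$ we have
$\abs{k-l}\le\frac12\abs a_B(k+l+1)^{1/2}$. If
$\abs a_B\le(k+l+1)^{1/6}$ we apply Lemma \ref{Elton:lem}, taking
adjoints when $l<k$. Otherwise we use
$1\le\abs a_B^{3/2}(k+l+1)^{-1/4}$. In both cases
$\norm{P_le^{ig\cdot x}P_k}\le C\abs g^2n^{-1/4}$, so (c) gives
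\[
\norm{P_lWP_k}\,\le\,Cn^{-1/4},\qquad k,l\in I.
\]
Now write $S=S'+S''$ with $S'=S\sum_{k\in I}P_k$. The Cauchy--Schwarz
inequality and \eqref{harm:eq} give
\[
\norm{S'WS'}\,\le\,Cn^{-1/4}\sum_{k\in I}\abs{\lambda_k-E}^{-1}
\,\le\,Cn^{-1/4}(\delta^{-1}+\ln(n)).
\]
Since $\norm{S''}\le Cn^{-1/4}$, the remaining terms contribute at most
$Cn^{-1/4}\delta^{-1/2}$.
\end{proof}

For the random part we need to know how little of a high Landau state
can lie in the support of one $u_j$. The bound on $P_l$ below is known
(see \cite{PRV}); we include a short proof.

\begin{lem}
\label{loc:lem}
Let $\chi$ be the indicator function of the support of some $u_j$. Then
\[
\norm{\chi P_l}^2\le C\lambda_l^{-1/2}
\quad\text{and}\quad
\norm{\chi S}^2\le Cn^{-1/2}(\delta^{-1}+\ln(n)).
\]
\end{lem}

\begin{proof}
Using a magnetic translation we may take $j=0$. Let $\eta$ be a smooth
real function equal to $1$ on the support of $u$ and supported in
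$[-b,b]^2$. Choose a smooth function $f$ with $f'\ge0$, $f'$ compactly
supported and $f'=1$ on $[-b,b]$. With $f=f(x_1)$ we have
\[
i[H_B,\,f\Pi_1+\Pi_1f]\,=\,4\Pi_1f'\Pi_1-f'''+4Bf\Pi_2.
\]
Let $\psi=P_l\psi$ be a unit vector. Every polynomial in $\Pi_1,\Pi_2$
maps $\psi$ into $L^2$, and the left hand side has zero expectation in
$\psi$. As $\norm{\Pi_2\psi}\le\lambda_l^{1/2}$, we get
$\norm{\eta\Pi_1\psi}^2\le C\lambda_l^{1/2}$. The same argument in the
variable $x_2$ gives $\norm{\eta\Pi_2\psi}^2\le C\lambda_l^{1/2}$.
Therefore
\[
\lambda_l\norm{\eta\psi}^2
\,=\,\norm{\eta\Pi_1\psi}^2+\norm{\eta\Pi_2\psi}^2
-\tfrac12\ipd{(\Delta\eta^2)\psi}\psi
\,\le\,C\lambda_l^{1/2},
\]
which is the first estimate. For the second, expand $\chi S^2\chi$ over
the Landau levels. Those with $n/2\le l\le2n$ are handled by the first
estimate and \eqref{harm:eq}. On the span of the others $S^2$ has norm
at most $C/n$.
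\end{proof}

\subsection*{Main estimate}

We use the non-commutative Khintchine inequality in the following form
(see \cite{Bu}). If $A_j$ are finitely many self-adjoint
Hilbert--Schmidt operators, $e_j$ are independent random signs and $p$
is a positive integer, then
\[
\E\Trace\Bigl(\sum_je_jA_j\Bigr)^{2p}
\,\le\,(2p)^p\,\Trace\Bigl(\sum_jA_j^2\Bigr)^p.
\]
The case of operators follows from that of matrices by finite rank
approximation. Let $(\omega_j')$ be an independent copy of $(\omega_j)$.
By Jensen's inequality, replacing $\omega_j$ with
$e_j(\omega_j-\omega_j')$ can only increase the left hand side of the
next formula. Hence
\begin{equation}
\label{Khin:eq}
\E\Trace\Bigl(\sum_j\omega_jA_j\Bigr)^{2p}
\,\le\,(8m_0^2p)^p\,\Trace\Bigl(\sum_jA_j^2\Bigr)^p.
\end{equation}
Cancellation of this kind has been used for weak random potentials
without a magnetic field; see \cite{Bo,BDH}.

Set $\En_n=\{E:\delta_n\le\abs{E-\lambda_n}\le B\}$.

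\begin{prop}
\label{key:prop}
The constant $C_0\ge1$ can be chosen so that the following holds for all
large $n$, all $E\in\En_n$ and all $s\in[0,1]$. We have
$\dist(E,\sigma(H_s^\emptyset))\ge\frac12n^{-1/4}$, and for every finite
$\Lambda\subset\Z^2$
\[
\Prob\bigl\{\dist(E,\sigma(H_s^\Lambda))<\tfrac12n^{-1/4}\bigr\}
\,\le\,C\abs\Lambda\,n^{-14}.
\]
\end{prop}

\begin{proof}
For large $n$ we have $\ln(n)\le\delta_n^{-1}$, so Lemma \ref{per:lem}
gives $\norm{SWS}\le1/4$. Put $A_j=Su_jS$ and
$Y=\sum_{j\in\Lambda}\omega_jA_j$. For $\psi$ in the domain of $H_B$,
\[
S(H_s^\Lambda-E)\psi\,=\,\bigl(\sgn(H_B-E)+sSWS+sY\bigr)S^{-1}\psi.
\]
If $\norm Y\le1/4$, the operator in brackets has an inverse of norm at
most $2$. Then $\norm\psi\le2\norm S^2\norm{(H_s^\Lambda-E)\psi}$, and
so $\dist(E,\sigma(H_s^\Lambda))\ge\delta/2\ge\frac12n^{-1/4}$. This
proves the first claim, and it remains to bound
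$\Prob\{\norm Y>1/4\}$.

Lemma \ref{loc:lem} gives $u_jS^2u_j\le Cn^{-1/2}\delta_n^{-1}u_j^2$.
Since $\sum_ju_j^2$ is bounded,
\[
\Bigl\lVert\sum_{j\in\Lambda}A_j^2\Bigr\rVert
\,\le\,C_1n^{-1/2}\delta_n^{-2}
\,=\,\frac{C_1}{C_0^2\ln(n)}\,=:\,v,
\]
where $C_1$ does not depend on $C_0$. By \eqref{dia:eq} we also have
\[
\norm{A_j}_2\,=\,\norm{u_j^{1/2}S^2u_j^{1/2}}_2
\,\le\,C\norm{S^2(H_B+1)}\,\le\,Cn^{5/4}.
\]
Take $p=\lceil17\ln(n)\rceil$, and fix $C_0$ so large that
$128m_0^2pv\le e^{-1}$. Markov's inequality and \eqref{Khin:eq} now give
\[
\Prob\{\norm Y>1/4\}
\,\le\,(128m_0^2p)^p\,v^{p-1}\sum_{j\in\Lambda}\norm{A_j}_2^2
\,\le\,Cp\,e^{-p}\abs\Lambda\,n^{5/2}
\,\le\,C\abs\Lambda\,n^{-14}.\qedhere
\]
\end{proof}

\section{Resolvent Estimates}
\label{res:sec}

Write $R^\Lambda(z)=(H_s^\Lambda-z)^{-1}$ and $R(z)=(H_s-z)^{-1}$. We
need the spectral averaging estimate (see \cite{CH1,CHK}). It states
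that for self-adjoint $A$, bounded $w\ge0$ and $z=E+i\epsilon$ with
$\epsilon>0$,
\[
\int_\R\epsilon\,\norm{(A+tw-z)^{-1}w^{1/2}\phi}^2\,dt
\,\le\,\pi\norm\phi^2.
\]
Let $\E_j$ denote expectation over $\omega_j$ alone. If $s>0$,
$j\in\Lambda$ and $K$ is a non-random Hilbert--Schmidt operator, it
follows that
\begin{align}
\label{av1:eq}
\epsilon\,\E_j\norm{R^\Lambda(z)u_j^{1/2}K}_2^2
&\,\le\,Cs^{-1}\norm K_2^2,\\
\label{av2:eq}
\E_j\norm{1_I(H_s^\Lambda)u_j^{1/2}K}_2^2
&\,\le\,Cs^{-1}\abs I\,\norm K_2^2
\end{align}
for any bounded interval $I$. To get \eqref{av2:eq} from \eqref{av1:eq},
take $E$ to be the centre of $I$ and $\epsilon=\abs I$.

\medskip

For the rest of this section $n$ is large, $E\in\En_n$,
$0<\epsilon\le1$ and $s\in[0,1]$. All constants are uniform in $E$,
$\epsilon$ and $s$. We must keep track of their dependence on $n$, so we
prove the necessary localisation estimates directly.

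If $\dist(E,\sigma(H_s^\Lambda))\ge\frac12n^{-1/4}$ then we have the
Combes--Thomas bound
\begin{equation}
\label{CT:eq}
\norm{\chi_xR^\Lambda(E\pm i\epsilon)\chi_y}
\,\le\,Cn^{1/4}e^{-\abs{x-y}/n}.
\end{equation}
Indeed, conjugation by $e^{a\cdot x}$ with $\abs a=1/n$ adds
$2ia\cdot\Pi-\abs a^2$ to the operator, while
$\norm{\Pi_iR^\Lambda(E\pm i\epsilon)}\le Cn^{3/4}$.

The next lemma is a Wegner estimate.

\begin{lem}
\label{Weg:lem}
For any finite non-empty $\Lambda$ and any $t>0$,
\[
\Prob\{\dist(E,\sigma(H_s^\Lambda))<t\}\,\le\,Cn^3\abs\Lambda^2t.
\]
\end{lem}

\begin{proof}
We may assume $t\le\frac14n^{-1/4}$, since otherwise the right hand side
exceeds $1$. By Proposition \ref{key:prop} we may also assume $s>0$. Let
$Q=1_{[E-t,E+t]}(H_s^\Lambda)$ and $K_j=u_j^{1/2}R^\emptyset(E)$.
Proposition \ref{key:prop} and \eqref{dia:eq} give
$\norm{R^\emptyset(E)}\le2n^{1/4}$ and $\norm{K_j}_2\le Cn^{5/4}$. In
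the identity
\[
Q\,=\,Q(H_s^\Lambda-E)R^\emptyset(E)
-s\sum_{j\in\Lambda}\omega_jQu_j^{1/2}K_j
\]
the first term on the right has norm at most $1/2$. Thus $Q\ne0$ implies
$sm_0\sum_j\norm{Qu_j^{1/2}K_j}_2\ge1/2$. Using \eqref{av2:eq} we get
\[
\Prob\{Q\ne0\}\,\le\,4s^2m_0^2\abs\Lambda
\sum_{j\in\Lambda}\E\norm{Qu_j^{1/2}K_j}_2^2
\,\le\,Cn^{5/2}\abs\Lambda^2t.\qedhere
\]
\end{proof}

We now run a fixed energy multiscale argument, in the spirit of
\cite{FS,Sp}. For $L\ge n^2$ and $x\in\Z^2$ let
$\Lambda_L(x)=\{j\in\Z^2:\abs{j-x}_\infty\le L\}$. Let
$\widetilde\chi_{L,x}$ be the indicator function of
$\{y:\abs{y-x}_\infty\le L/2+1\}$. Let $\eta_{L,x}=\eta_{L,0}(\cdot-x)$
be a smooth real function supported in that set and equal to $1$ for
$\abs{y-x}_\infty\le L/2$, with derivatives bounded uniformly in $L$.
Define
\[
X_L(x)\,=\,\min\Bigl\{1,\ \max_\pm\,
\norm{[H_B,\eta_{L,x}]R^{\Lambda_L(x)}(E\pm i\epsilon)\chi_x}\Bigr\}.
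\]
This depends only on the $\omega_j$ with $j\in\Lambda_L(x)$, and its law
does not depend on $x$.

Suppose $\Lambda\supset\Lambda_L(x)$ and $z=E\pm i\epsilon$. The
potentials in $H_s^\Lambda$ and $H_s^{\Lambda_L(x)}$ agree on the
support of $\eta=\eta_{L,x}$, so
\[
\eta R^\Lambda(z)\,=\,R^{\Lambda_L(x)}(z)\eta
+R^{\Lambda_L(x)}(z)[H_B,\eta]R^\Lambda(z).
\]
It follows that
\begin{equation}
\label{GRI:eq}
\norm{\chi_xR^\Lambda(z)f}\,\le\,
X_L(x)\,\norm{\widetilde\chi_{L,x}R^\Lambda(z)f}
\quad\text{whenever }\widetilde\chi_{L,x}f=0
\end{equation}
(this is trivial when $X_L(x)=1$). In the other direction,
$R^{\Lambda_L(0)}(z)\chi_0f$ solves the homogeneous equation near the
support of $\nabla\eta_{L,0}$. The usual interior estimate for
$\Pi_1,\Pi_2$ therefore gives
\begin{equation}
\label{Cacc:eq}
X_L(0)\,\le\,Cn^{1/2}\max_\pm
\sum_{y\,:\,\abs{\abs y_\infty-L/2}\le3}
\norm{\chi_yR^{\Lambda_L(0)}(E\pm i\epsilon)\chi_0}.
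\end{equation}
There are at most $CL$ terms in the sum.

\begin{lem}
\label{MSA:lem}
Let $L_k=6^kn^2$. If $n$ is large then
$\E\,X_{L_k}(0)^{1/8}\le\exp(-(3/2)^k)$ for all $k\in\NZ$.
\end{lem}

\begin{proof}
Set $a_L=\E\,X_L(0)^{1/8}$. Since $\abs{\Lambda_{L_0}(0)}\le9n^4$,
Proposition \ref{key:prop} shows that \eqref{CT:eq} holds for
$\Lambda=\Lambda_{L_0}(0)$ outside an event of probability $Cn^{-10}$.
When it holds, \eqref{Cacc:eq} gives $X_{L_0}(0)\le Cn^3e^{-n/2}$. Hence
\begin{equation}
\label{start:eq}
a_{L_0}\,\le\,Cn^{-10}.
\end{equation}

Now let $L\ge n^2$, $\Lambda=\Lambda_{6L}(0)$ and
$N=\dist(E,\sigma(H_s^\Lambda))^{-1}$. Suppose
$\abs{\abs y_\infty-3L}\le3$. Then $\Lambda_L(0)$ and $\Lambda_L(y)$ are
disjoint subsets of $\Lambda$, and
$\widetilde\chi_{L,0}\widetilde\chi_{L,y}=0$. Apply \eqref{GRI:eq} at
$y$, take adjoints, and apply it again at $0$. This gives
\[
\norm{\chi_yR^\Lambda(z)\chi_0}
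\,\le\,X_L(y)\,\norm{\chi_0R^\Lambda(\bar z)\widetilde\chi_{L,y}}
\,\le\,X_L(y)X_L(0)N.
\]
Lemma \ref{Weg:lem} implies $\E N^{1/2}\le C(n^3L^4)^{1/2}$. The
variables $X_L(y)$ and $X_L(0)$ are independent and at most $1$. So
H\"older's inequality gives
\begin{align*}
\E\bigl(X_L(y)X_L(0)N\bigr)^{1/8}
&\,\le\,\bigl(\E(X_L(y)X_L(0))^{1/6}\bigr)^{3/4}\bigl(\E N^{1/2}\bigr)^{1/4}\\
&\,\le\,Cn^{3/8}L^{1/2}a_L^{3/2}.
\end{align*}
We insert this in \eqref{Cacc:eq} at scale $6L$ and use the
subadditivity of $t^{1/8}$. For large $n$ the result is
\[
a_{6L}\,\le\,Cn^{7/16}L^{3/2}a_L^{3/2}\,\le\,L^2a_L^{3/2}.
\]
Thus $b_k=6^8L_k^4a_{L_k}$ satisfies $b_{k+1}\le b_k^{3/2}$. By
\eqref{start:eq} we have $b_0\le Cn^{-2}\le e^{-1}$ for large $n$, and
the lemma follows.
\end{proof}

The second moment bound below is of the type introduced by Graf
\cite{G}.

\begin{prop}
\label{Green:prop}
For large $n$ and every $r\ge0$ we have
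$\epsilon\,\tn{R(E+i\epsilon)}_r^2\le C(n,r)$.
\end{prop}

\begin{proof}
Let $z=E+i\epsilon$. We have
\[
R^\emptyset(z)\,=\,(H_B+1)^{-1}+R^\emptyset(z)(z+1-sW)(H_B+1)^{-1}.
\]
Together with \eqref{dia:eq}, \eqref{CT:eq} and Proposition
\ref{key:prop}, this shows that $\norm{\chi_xR^\emptyset(z)\chi_0}_2$
decays exponentially in $x$, with constants depending only on $n$. This
settles the case $s=0$. For $s>0$ write
\begin{equation}
\label{BS:eq}
R(z)\chi_0\,=\,R^\emptyset(z)\chi_0
-s\sum_{j\in\Z^2}\omega_jR(z)u_j^{1/2}K_j,
\qquad K_j=u_j^{1/2}R^\emptyset(z)\chi_0.
\end{equation}
The $K_j$ are non-random and $\norm{K_j}_2$ decays exponentially.

Suppose $\abs{x-j}_\infty\ge2L_0$, and let $k$ be the largest integer
with $2L_k\le\abs{x-j}_\infty$. Then $\widetilde\chi_{L_k,x}u_j=0$, so
\eqref{GRI:eq} gives
\[
\norm{\chi_xR(z)u_j^{1/2}K_j}_2\,\le\,
X_{L_k}(x)\,\norm{R(z)u_j^{1/2}K_j}_2.
\]
The factor $X_{L_k}(x)$ does not depend on $\omega_j$. We square,
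average over $\omega_j$ using \eqref{av1:eq}, and then apply Lemma
\ref{MSA:lem} with $X_{L_k}^2\le X_{L_k}^{1/8}$. Since
$L_k>\abs{x-j}_\infty/12$, we obtain
\[
s^2\epsilon\,\E\norm{\chi_xR(z)u_j^{1/2}K_j}_2^2
\,\le\,C(n,m)\jb{x-j}^{-m}\norm{K_j}_2^2
\]
for every $m$. When $\abs{x-j}_\infty<2L_0$ the same bound follows from
\eqref{av1:eq} alone. Take $m=2r+3$ and apply the triangle inequality to
\eqref{BS:eq}. This gives
\[
\epsilon^{1/2}\tn{R(z)}_r\,\le\,
C(n,r)\Bigl(1+\sum_j\jb j^r\norm{K_j}_2\Bigr)\,\le\,C(n,r).\qedhere
\]
\end{proof}

\section{The Fermi Projection}
\label{fermi:sec}

In this section energies are confined to an arbitrary bounded interval
$I_0$, on which the constants may depend. We write $\M_q^s$ and
$\Hall_s$ for the moments and the Hall conductance of $H_s$.

For each $m$ there is an $m'$ such that
\begin{equation}
\label{kernel:eq}
\norm{\chi_xg(H_s)\chi_y}_2\,\le\,C(m)\norm g_{C^{m'}}\jb{x-y}^{-m},
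\qquad g\in C_0^\infty(I_0),
\end{equation}
uniformly in $\omega$ and $s$. With the operator norm on the left this
is the standard kernel estimate of \cite{GK1}. To pass to
\eqref{kernel:eq}, use $\norm A_2^2\le\norm A\,\norm A_1$ and
\begin{equation}
\label{tr:eq}
\norm{\chi_xg(H_s)\chi_y}_1\,\le\,
\norm g_\infty\norm{1_{I_0}(H_s)\chi_x}_2\norm{1_{I_0}(H_s)\chi_y}_2
\,\le\,C\norm g_\infty,
\end{equation}
which follows from \eqref{dia:eq}.

The next lemma says that the integrated density of states is locally
Lipschitz (compare \cite{CH1,CHK}). It is the only place where we need
the lower bound on $\sum_ju_j$.

\begin{lem}
\label{IDS:lem}
If $s\in(0,1]$ and $I\subset I_0$ is an interval, then
$\tn{1_I(H_s)}_0^2\le Cs^{-1}\abs I$.
\end{lem}

\begin{proof}
Let $Q=1_I(H_s)$ and $G=(H_B+1)^{-1}\chi_0$. Since
$\chi_0=(H_s+1)G-sVG$,
\[
\norm{Q\chi_0}_2\,\le\,C\norm{QG}_2+\norm{QWG}_2
+m_0\sum_j\norm{Qu_jG}_2.
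\]
In the first two terms insert $1=\sum_ju_j/\bar u$ after $Q$, where
$\bar u=\sum_ju_j$. The right hand side is then bounded by three sums of
the form $C\sum_j\norm{Qu_j^{1/2}K_j}_2$. In each the $K_j$ are
non-random, and $\sum_j\norm{K_j}_2\le C$ by \eqref{dia:eq} and (b). Now
apply Minkowski's inequality and \eqref{av2:eq}.
\end{proof}

To reach the exponent in Theorem \ref{main:thm}(iii) we must control
\eqref{defHall:eq} using only slightly more than a second moment of the
Fermi projection. Related criteria appear in \cite{BES,AG,SS}.

\begin{lem}
\label{S3:lem}
Let $r>1$ and let $A$ be covariant with $\norm A\le1$. Then
\[
\E\,\norm{[A,Z]}_3^3\,\le\,C(r)\,\tn A_r^2.
\]
\end{lem}

\begin{proof}
Set $T=[A,Z]$. On the squares centred at $x$ and $y$, the function $Z$
differs from a single constant by at most $C\jb{x-y}/\jb y$. Hence
\begin{equation}
\label{block:eq}
\norm{\chi_xT\chi_y}\,\le\,C\jb{x-y}\jb y^{-1}\norm{\chi_xA\chi_y},
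\end{equation}
and the same holds for Hilbert--Schmidt norms. For $k\in\NZ$ let $T_k$
be the sum of $T\chi_y$ over $2^k\le\jb y<2^{k+1}$. Write
$T_k=T_k'+T_k''$, where $T_k'$ consists of the blocks with
$\jb{x-y}\le2^{k/6}$.

Each row and column of $T_k'$ has at most $C2^{k/3}$ non-zero blocks. By
\eqref{block:eq} and the Schur test, $\norm{T_k'}\le C2^{-k/2}$. Since
$\norm{T_k}\le2$, we also get $\norm{T_k''}\le C$. There are at most
$C2^{2k}$ values of $y$, so \eqref{block:eq} and covariance give
\[
\E\norm{T_k'}_2^2\,\le\,C\tn A_1^2
\quad\text{and}\quad
\E\norm{T_k''}_2^2\,\le\,C2^{-k(r-1)/3}\tn A_r^2.
\]
Using $\norm\cdot_3^3\le\norm\cdot\,\norm\cdot_2^2$ we obtain
\[
(\E\norm{T_k}_3^3)^{1/3}\,\le\,
C\bigl(2^{-k/6}+2^{-k(r-1)/9}\bigr)\tn A_r^{2/3}.
\]
Summing over $k$ completes the proof.
\end{proof}

\begin{prop}
\label{const:prop}
Let $\varphi=1$ on an open interval $I$, and let $\Sigma\subset[0,1]$ be
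an interval (possibly a single point). Suppose $q>2$ and
$0\le\alpha<q/2-1$. Suppose also that, for some $C_2$ and all
$s\in\Sigma$,
\begin{align}
\label{slow:eq}
\M_q^s(\varphi,T)&\,\le\,C_2T^\alpha&&\text{for all $T\ge1$,}\\
\label{Lip:eq}
\tn{1_{I'}(H_s)}_0^2&\,\le\,C_2\abs{I'}
&&\text{for all intervals $I'\subset I$.}
\end{align}
Then $\Hall_s(E)$ is defined for all $(E,s)\in I\times\Sigma$, and does
not depend on $(E,s)$.
\end{prop}

\begin{proof}
It is enough to let $E$ range over a compact subinterval of $I$.
Constants in this proof may depend on that subinterval and on the data
in the hypotheses.

Choose a smooth function $\vartheta$ equal to $1$ on $(-\infty,-1]$ and
to $0$ on $[-\frac12,\infty)$. Put
\[
\vartheta_k(\lambda)=\vartheta(2^k(\lambda-E))
\quad\text{and}\quad
f_k=\vartheta_{k+1}-\vartheta_k.
\]
Then $f_k$ is a translate and dilate of a fixed function in
$C_0^\infty(\R)$, and is supported in $[E-2^{-k},E]$. Fix $k_0$ so that
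this interval lies in $I$ for $k\ge k_0$. The Fermi projection of $H_s$
is given by the strongly convergent series
\begin{equation}
\label{dyadic:eq}
F_{E,s}\,=\,\vartheta_{k_0}(H_s)+\sum_{k\ge k_0}f_k(H_s).
\end{equation}

By \eqref{Lip:eq} we have $\tn{f_k(H_s)}_0\le C2^{-k/2}$. Next let
$\mu(t)=\tn{e^{-itH_s}\varphi(H_s)}_{q/2}$. This is an even function of
$t$, by covariance. From \eqref{slow:eq} and the Cauchy--Schwarz
inequality, $\int_0^T\mu(t)\,dt\le CT^{1+\alpha/2}$ for $T\ge1$. Now
\[
f_k(H_s)\,=\,\int_\R\widehat f_k(t)\,e^{-itH_s}\varphi(H_s)\,dt,
\qquad
\abs{\widehat f_k(t)}\le C(m)2^{-k}(1+2^{-k}\abs t)^{-m}
\]
for every $m$. Splitting the integral dyadically in $2^{-k}\abs t$ gives
$\tn{f_k(H_s)}_{q/2}\le C2^{k\alpha/2}$. Choose $r$ with
$1<r<q/(2+2\alpha)$. H\"older's inequality yields
\[
\tn{f_k(H_s)}_r\,\le\,
\tn{f_k(H_s)}_0^{1-2r/q}\,\tn{f_k(H_s)}_{q/2}^{2r/q}
\,\le\,C2^{-k(1-2r(1+\alpha)/q)/2}.
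\]
The exponent is negative, so \eqref{dyadic:eq} converges in
$\tn\cdot_r$, uniformly in $(E,s)$.

Since $H_s$ is uniformly bounded below, each term of \eqref{dyadic:eq}
is a $C_0^\infty$ function of $H_s$. It depends continuously on $(E,s)$
in operator norm, uniformly in $\omega$. By \eqref{tr:eq},
\eqref{kernel:eq} and dominated convergence it is therefore continuous
in $\tn\cdot_r$. Thus $F_{E,s}$ is finite and continuous in
$\tn\cdot_r$.

Apply Lemma \ref{S3:lem} to $F_{E,s}$ and to differences of such
projections. It shows that
\[
F_{E,s}-ZF_{E,s}Z^*\,=\,[F_{E,s},Z]Z^*
\]
is finite and continuous in the norm $(\E\norm\cdot_3^3)^{1/3}$. Hence
$\Hall_s(E)$ is defined, and its expectation is continuous in $(E,s)$.

Finally, up to a fixed sign, $\Hall_s(E)$ is the Fredholm index of
$F_{E,s}ZF_{E,s}$ on the range of $F_{E,s}$ (see \cite{ASS}). Shifting
$\omega$ amounts to translating $Z$. This changes $Z$ by a bounded
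function vanishing at infinity, and so changes $ZF_{E,s}$ by a compact
operator. By ergodicity the index is almost surely constant, and its
expectation is therefore an integer. A continuous integer valued
function on a connected set is constant.
\end{proof}

\section{Proof of Theorem \ref{main:thm}}
\label{pf:sec}

Fix $C_0$ as in Proposition \ref{key:prop}. Let $n$ be so large that the
results of Sections \ref{mat:sec} and \ref{res:sec} apply to $n-1$, $n$
and $n+1$, and that $\delta_{n-1}$, $\delta_n$ and $\delta_{n+1}$ are
less than $B/2$. Note that $J_n\subset\En_n\cup\En_{n+1}$.

\subsection*{Localisation}

Let $\varphi\in C_0^\infty(J_n)$, $T\ge1$ and $\epsilon=1/T$. Applying
Plancherel's theorem in $t$ to $e^{-\epsilon t}e^{-itH_s}$ on
$[0,\infty)$ gives
\[
\M_q^s(\varphi,T)\,\le\,C(q)\int_\R
\epsilon\,\tn{\varphi(H_s)R(E+i\epsilon)}_{q/2}^2\,dE.
\]
Suppose first that $E\notin J_n$. Each derivative of
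$\varphi(\lambda)/(\lambda-E-i\epsilon)$ is then $O(\jb E^{-1})$,
uniformly in $\epsilon$. By \eqref{kernel:eq} the integrand is
$O(\jb E^{-2})$. If $E\in J_n$, we insert $\sum_y\chi_y$ between the two
factors. The deterministic bound \eqref{kernel:eq} gives
\[
\tn{\varphi(H_s)R(E+i\epsilon)}_{q/2}
\,\le\,C(\varphi,q)\,\tn{R(E+i\epsilon)}_{q/2},
\]
so the integrand is bounded by Proposition \ref{Green:prop}. Therefore
\begin{equation}
\label{bounded:eq}
\sup_{s\in[0,1]}\ \sup_{T\ge1}\ \M_q^s(\varphi,T)\,<\,\infty.
\end{equation}

Now take $s=1$ and $q=2$. By Fatou's lemma and covariance, almost surely
\[
\liminf_{T\to\infty}\frac1T\int_0^T
\norm{\jb xe^{-itH}\varphi(H)\chi_y}_2^2\,dt\,<\,\infty
\quad\text{for all }y\in\Z^2.
\]
By the RAGE theorem, the range of $\varphi(H)\chi_y$ then lies in the
pure point subspace of $H$. Letting $\varphi$ run through a countable
family whose supports exhaust $J_n$ proves (i).

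\subsection*{The Hall conductance}

Call an energy \emph{regular} if $\Hall$ is defined and constant in a
neighbourhood of it. For $s=1$, condition \eqref{Lip:eq} holds on every
bounded interval by Lemma \ref{IDS:lem}. Proposition \ref{const:prop}
with $\Sigma=\{1\}$ therefore gives the following criterion.
\begin{itemize}
\item[$(*)$] Suppose $\varphi=1$ near $E$, $q>2$, and
$\M_q(\varphi,T)=O(T^\alpha)$ for some $\alpha$ with
$0\le\alpha<q/2-1$. Then $E$ is regular.
\end{itemize}
By \eqref{bounded:eq} every point of $J_n$ is regular, so $\Hall$ is
constant on $J_n$.

To find its value, let $I=(\lambda_n+B/2,\lambda_n+3B/2)$ and choose
$\varphi\in C_0^\infty(J_n)$ equal to $1$ on $I$. Condition
\eqref{slow:eq} holds for all $s\in[0,1]$, with $q=4$ and $\alpha=0$, by
\eqref{bounded:eq}. Let $v_0$ be a non-random bound for $\abs V$. If
$sv_0\le B/2$ then $I$ does not meet $\sigma(H_s)$, and \eqref{Lip:eq}
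is trivial. For the remaining $s$ it holds uniformly by Lemma
\ref{IDS:lem}. Proposition \ref{const:prop} with $\Sigma=[0,1]$ now
shows that $\Hall_1=\Hall_0$ on $I$. For $s=0$ the Fermi projection is
$P_0+\dots+P_n$, so the common value is $n+1$. This proves (ii).

\subsection*{Delocalisation}

By the above, $\Hall=n$ on $J_{n-1}$ and $\Hall=n+1$ on $J_n$. If every
point of $[\lambda_n-\delta_n,\lambda_n+\delta_n]$ were regular, then
$\Hall$ would be locally constant on the interval
\[
J_{n-1}\cup[\lambda_n-\delta_n,\lambda_n+\delta_n]\cup J_n,
\]
which is impossible. Hence there is an energy $E_n$ with
$\abs{E_n-\lambda_n}\le\delta_n$ which is not regular. If the upper
limit in (iii) were less than $q/2-1$, for some $q>2$ and some $\varphi$
equal to $1$ near $E_n$, then $(*)$ would make $E_n$ regular. This
proves (iii) and completes the proof of Theorem \ref{main:thm}.

\begin{thebibliography}{GKS2}

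\bibitem[AG]{AG} M.~Aizenman and G.~M.~Graf, \emph{Localization bounds
for an electron gas}, J.\ Phys.\ A \textbf{31} (1998), 6783--6806.

\bibitem[AM]{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at
large disorder and at extreme energies: an elementary derivation},
Comm.\ Math.\ Phys.\ \textbf{157} (1993), 245--278.

\bibitem[ASS]{ASS} J.~E.~Avron, R.~Seiler and B.~Simon, \emph{Charge
deficiency, charge transport and comparison of dimensions}, Comm.\
Math.\ Phys.\ \textbf{159} (1994), 399--422.

\bibitem[BES]{BES} J.~Bellissard, A.~van Elst and H.~Schulz-Baldes,
\emph{The noncommutative geometry of the quantum Hall effect}, J.\
Math.\ Phys.\ \textbf{35} (1994), 5373--5451.

\bibitem[BDH]{BDH} A.~Black, R.~Drogin and F.~Hern\'andez,
\emph{Self-consistent equations and quantum diffusion for the Anderson
model}, preprint (2025).

\bibitem[Bo]{Bo} J.~Bourgain, \emph{On random Schr\"odinger operators on
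$\Z^2$}, Discrete Contin.\ Dyn.\ Syst.\ \textbf{8} (2002), 1--15.

\bibitem[Bu]{Bu} A.~Buchholz, \emph{Optimal constants in Khintchine type
inequalities for fermions, Rademachers and $q$-Gaussian operators},
Bull.\ Pol.\ Acad.\ Sci.\ Math.\ \textbf{53} (2005), 315--321.

\bibitem[CH1]{CH1} J.-M.~Combes and P.~D.~Hislop, \emph{Localization for
some continuous, random Hamiltonians in $d$-dimensions}, J.\ Funct.\
Anal.\ \textbf{124} (1994), 149--180.

\bibitem[CH2]{CH2} J.-M.~Combes and P.~D.~Hislop, \emph{Landau
Hamiltonians with random potentials: localization and the density of
states}, Comm.\ Math.\ Phys.\ \textbf{177} (1996), 603--629.

\bibitem[CHK]{CHK} J.-M.~Combes, P.~D.~Hislop and F.~Klopp, \emph{An
optimal Wegner estimate and its application to the global continuity of
the integrated density of states for random Schr\"odinger operators},
Duke Math.\ J.\ \textbf{140} (2007), 469--498.

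\bibitem[E]{E} D.~M.~Elton, \emph{Asymptotics for the eigenvalues of the
harmonic oscillator with a quasi-periodic perturbation}, arXiv preprint
(December 2003).

\bibitem[FS]{FS} J.~Fr\"ohlich and T.~Spencer, \emph{Absence of
diffusion in the Anderson tight binding model for large disorder or low
energy}, Comm.\ Math.\ Phys.\ \textbf{88} (1983), 151--184.

\bibitem[GK1]{GK1} F.~Germinet and A.~Klein, \emph{Operator kernel
estimates for functions of generalized Schr\"odinger operators}, Proc.\
Amer.\ Math.\ Soc.\ \textbf{131} (2003), 911--920.

\bibitem[GK2]{GK2} F.~Germinet and A.~Klein, \emph{Explicit finite
volume criteria for localization in continuous random media and
applications}, Geom.\ Funct.\ Anal.\ \textbf{13} (2003), 1201--1238.

\bibitem[GKS1]{GKS1} F.~Germinet, A.~Klein and J.~H.~Schenker,
\emph{Dynamical delocalization in random Landau Hamiltonians}, Ann.\ of
Math.\ \textbf{166} (2007), 215--244.

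\bibitem[GKS2]{GKS2} F.~Germinet, A.~Klein and J.~H.~Schenker,
\emph{Quantization of the Hall conductance and delocalization in ergodic
Landau Hamiltonians}, Rev.\ Math.\ Phys.\ \textbf{21} (2009),
1045--1080.

\bibitem[G]{G} G.~M.~Graf, \emph{Anderson localization and the
space-time characteristic of continuum states}, J.\ Stat.\ Phys.\
\textbf{75} (1994), 337--346.

\bibitem[K]{K} D.~E.~Khmelnitskii, \emph{Quantum Hall effect and
additional oscillations of conductivity in weak magnetic fields}, Phys.\
Lett.\ A \textbf{106} (1984), 182--183.

\bibitem[L]{L} R.~B.~Laughlin, \emph{Levitation of extended-state bands
in a strong magnetic field}, Phys.\ Rev.\ Lett.\ \textbf{52} (1984),
2304.

\bibitem[PRV]{PRV} A.~Pushnitski, G.~Raikov and C.~Villegas-Blas,
\emph{Asymptotic density of eigenvalue clusters for the perturbed Landau
Hamiltonian}, Comm.\ Math.\ Phys.\ \textbf{320} (2013), 425--453.

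\bibitem[RS]{RS} M.~E.~Raikh and T.~V.~Shahbazyan, \emph{High Landau
levels in a smooth random potential for two-dimensional electrons},
Phys.\ Rev.\ B \textbf{47} (1993), 1522--1531.

\bibitem[SS]{SS} H.~Schulz-Baldes and T.~Stoiber, \emph{Harmonic
Analysis in Operator Algebras and its Applications to Index Theory and
Topological Solid State Systems}, Springer, 2022.

\bibitem[Sp]{Sp} T.~Spencer, \emph{Localization for random and
quasiperiodic potentials}, J.\ Stat.\ Phys.\ \textbf{51} (1988),
1009--1019.

\bibitem[W]{W} W.-M.~Wang, \emph{Microlocalization, percolation, and
Anderson localization for the magnetic Schr\"odinger operator with a
random potential}, J.\ Funct.\ Anal.\ \textbf{146} (1997), 1--26.

\end{thebibliography}

\end{document}
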